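\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
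\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Transcendence of Motivic Zeta Functions in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-singular projective variety over a field $k$ of characteristic zero whose maximal rationally connected quotient has dimension at least $2$, for instance any non-uniruled variety of dimension at least $2$. We prove that the motivic zeta function of $X$ is irrational over $K_0(\Var_k)[1/\L]$. More strongly, there is a field-valued motivic measure sending $\L$ to $1$ under which its coefficients generate a field of infinite transcendence degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero, $K_0(\Var_k)$ the Grothendieck ring of varieties over $k$, and $\L$ the class of the affine line. A ring homomorphism out of $K_0(\Var_k)$ is called a \emph{motivic measure}. Kapranov \cite{Ka} attached to each quasi-projective variety $X$ the series
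$$\zeta_X(t)=\sum_{n=0}^\infty[\Sym^nX]\,t^n,\qquad \Sym^nX=X^n/\Sigma_n.$$
We call a power series \emph{rational} if it becomes a polynomial on multiplication by some polynomial with constant term $1$.

Kapranov established rationality for curves with a rational point and asked whether it persists in higher dimension, at least under measures with values in a field. Larsen and Lunts found counterexamples \cite{LL1}, and then showed that a complex surface has rational zeta function exactly when its Kodaira dimension is $-\infty$ \cite{LL2}. Shein \cite{Sh} extended the irrationality statement to complex varieties of dimension at least $2$ having non-negative Kodaira dimension or a non-zero holomorphic form of positive even degree. These proofs take place modulo $\L$. They therefore say nothing about $K_0(\Var_k)[1/\L]$, over which Denef and Loeser \cite[Conjecture 7.5.1]{DL} expected rationality. Larsen and Lunts \cite{LL3} disproved that conjecture by means of a Kummer surface over $\Q$. Their argument depends on the size of its mod $l$ Galois images.

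In this paper, we show that the conjecture fails for \emph{every} non-singular projective variety whose maximal rationally connected (MRC) quotient has dimension at least $2$, in any dimension and over any field of characteristic zero. Moreover, it fails under a measure with values in a field, and the resulting series is not even algebraic: infinitely many of its coefficients are algebraically independent (Theorem~\ref{main}). Over $\C$, one measure works for all $X$. The hypothesis covers all the cases of irrationality mentioned above, and the bound $2$ cannot be lowered. Our measure sends $\L$ to $1$, so we obtain nothing about rings in which $\L-1$ is invertible.

The measure comes from quantum cohomology. At a generic point, the quantum connection of $X$ splits into blocks, and Iritani \cite{Ir} determined the effect of a blow-up on this splitting. The idea of deriving birational invariants and motivic measures from the blocks is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, who call them atoms. Products of atoms are discussed in \cite{Gy}, and their formal exponents are used in \cite{CCKKM}. We attach to a block of rank $r$ a sum $P(y)=y^{c_1}+\dots+y^{c_r}$, modelled on the Steenbrink--Varchenko spectrum of a singularity. We prove that it is multiplicative if the odd coordinates are suitably weighted. This gives a measure $\mu$ with values in the group ring of the group $\Gamma$ generated by such sums.

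The plan is to find, in a resolution $Y_n$ of $\Sym^nX$, a block whose exponents $c_j$ are spread over an interval of length at least a constant times $n$, while its rank is $e^{o(n)}$. No subgroup of $\Gamma$ of finite rank contains such a sequence of sums. The spread comes from the MRC fibration. The rank bound is less evident, as we have no such bound on the Betti numbers of $Y_n$. We obtain it by realizing $Y_n$ and the orbifold $[X^n/\Sigma_n]$ as the two ends of a $\G_m$-action. The relevant eigenvalues of equivariant quantum multiplication at the two ends are Galois conjugate, so they have the same multiplicity. Finally, we choose $Y_n$ so that modulo $\L-1$ its class is a polynomial in the $[\Sym^mX]$. This replaces G\"ottsche's formula for Hilbert schemes of surfaces, which is used in \cite{LL3}.

In \S2, we define the sums $P(y)$ and establish their formal properties. In \S3, we construct $\mu$. The resolutions $Y_n$ are constructed in \S4, and the rank bound is proved in \S5. The main theorem is deduced in \S6.

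\section{Formal connections}

We fix an algebraically closed field $K\supseteq\C$. Let $S=K[[s_1,\dots,s_m]]$ and $O=S[\theta_1,\dots,\theta_N]$, where the $\theta_i$ are odd, i.e., anticommuting, variables. Modules are $\Z/2$-graded, and the usual sign rule applies. A \emph{connection over $O$} is a finite free $O[[z]]$-module $H$ with a flat connection $\nabla$ on $H[1/z]$ such that $z\nabla_{s_i}$, $z\nabla_{\theta_i}$ and $z^2\nabla_z$ preserve $H$. We write $U$ for the endomorphism of $H/(z,\theta)H$ induced by $-z^2\nabla_z$.

\begin{defn}
Let $H$ have rank $r$, and let $w=z^{1/e}$ with $e$ even. A \emph{normal form} of $H$ is a horizontal $O[[z]]$-linear map $g\colon H\to O((w))^r$, injective modulo $\theta$, where the target carries a connection
\begin{equation}\label{model}
d+d(u/z)+(a+\nu)\,dz/z.
\end{equation}
Here $u$ and $a$ are diagonal matrices with entries $u_j\in S[[w]]$ and $a_j\in\C$, and $\nu$ is a nilpotent matrix over $K$ commuting with both. A \emph{block} is a maximal set $J$ of indices on which $u_j \bmod w$ takes a single value $u_J\in S$.
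\end{defn}

Put $\eta_i=z^{-1/2}\theta_i$ and $\tilde O=S[\eta][[w]]$. We give the monomial $w^k\eta^I$ in the $j$th coordinate the \emph{order} $k/e+\re a_j$. The order of a vector is the least order of a monomial occurring in it, coefficients being taken in $S$.

We recall the classical theory for $m=N=0$ \cite[Chapter 3]{vdPS}. A normal form always exists if we allow $a_j\in K$. The $u_J$ are the eigenvalues of $U$, and $H$ is a direct sum of connections $H_J$ of rank $|J|$ lifting its generalized eigenspaces. A horizontal map between connections of the form (\ref{model}) can link $j$ to $j'$ only if $u_j\equiv u'_{j'}\pmod z$. After the regular parts of $u/z$ and $u'/z$ are removed by units, its $w^k$ coefficient can link them only if $a_j=a'_{j'}+k/e$. Thus horizontal maps respect blocks and do not lower order. For $m=0$ and any $N$, we still have $H=\bigoplus H_J$, as one sees by regarding $H$ as a connection over $K$ and $\theta_i,\nabla_{\theta_i}$ as horizontal maps.

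In general, let $\cD$ be the ring of operators on $O((w))^J$ generated by $\tilde O$, the $z\nabla_{s_i}$, and the $\partial_{\eta_i}=z^{1/2}\nabla_{\theta_i}$. Let $M_J$ be the $\cD$-module generated by the projection of $g(H)$. Since the $\eta_i$ and $\partial_{\eta_i}$ generate all endomorphisms of $\C[\eta]$, we have $M_J=L_J\otimes\C[\eta]$, where $L_J\subset S((w))^J$ is the $S[[w]]$-span of the $\eta$-coefficients of that projection.

The lattice spanned by $L_J$ over $\Frac(S)[[w]]$ has a basis whose terms of lowest order are independent over $\Frac(S)[w^{\pm1}]$. We call the orders $c_1,\dots,c_{|J|}$ of its members the \emph{exponents} of $J$. If $V^c\subset O((w))^J$ denotes the module of vectors of order at least $c$, they are characterized by
\begin{equation}\label{ranks}
\rank_S M_J/(M_J\cap V^c)=2^N\,\#\{(j,k)\mid k\ge0,\ c_j+k/e<c\}\qquad(c\in\R).
\end{equation}

Let $\Gamma$ be the multiplicative group of functions of $y>0$ generated by the non-empty finite sums $\sum y^{c_j}$ with $c_j\in\R$. It is torsion-free, so $\Z[\Gamma]$ is a domain. We define
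$$P_J(y)=\sum_j y^{c_j},\qquad \mu(H)=\sum_J[P_J]\in\Z[\Gamma].$$

\begin{lem}\label{formal}
Let $H$ have a normal form.
\begin{enumerate}
\item $\mu(H)$ depends only on the operators $\nabla_z,\nabla_{\theta_i}$, and may be computed over any algebraically closed field containing $S$.
\item $\mu(H)$ is unaffected by a change of coordinates in $O$, or by adjoining variables on which $H$ does not depend.
\item If $H'$ also has a normal form, so does the exterior product $H\boxtimes H'$. If the sums $u_J+u'_{J'}$ are distinct, then $\mu(H\boxtimes H')=\mu(H)\mu(H')$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a field containing $S$, two normal forms with the same $e$ differ by a horizontal isomorphism. It is independent of $\theta$, so it preserves blocks and order. A basis with independent lowest terms keeps this property when the field is enlarged or $e$ is replaced by a multiple. This gives (1). The tensor product of two such bases is another, and $L_{J\times J'}$ is spanned by $L_J\otimes L_{J'}$, which gives (3).

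Redundant variables do not alter the exponents. In new coordinates $s',\theta'$, we can write $u=u'+u''$, where $u'$ has entries in $K[[s']][[w]]$ and $u''\in(\theta)^2$. The matrix $\exp(u''/z)$ is invertible over $\tilde O$ and converts $g$ to a normal form in the new coordinates. Now $\tilde O$ is generated by $O[[w]]$ and $z^{-1/2}O^{\mathrm{odd}}$. The ring $\cD$ is generated by $\tilde O$, the $z\nabla_v$ for even vector fields $v$, and the $z^{1/2}\nabla_v$ for odd $v$. Hence $M_J$ and $V^c$ do not depend on the coordinates. Neither does the rank in (\ref{ranks}), which is a length at the generic point of $O$.
\end{proof}

The next result concerns unfoldings of the kind studied by Hertling and Manin \cite{HM}. It is the reason for giving $\theta_i$ the weight of $z^{1/2}$.

\begin{prop}\label{unfold}
Let $H$ be a connection over $O[[\xi]]$, where $\xi$ is an even or odd variable. Suppose that $H$ is generated by one even element $h$ under $O[[\xi,z]]$ and the operators $z\nabla_{s_i},z\nabla_{\theta_i}$. If $H/\xi H$ has a normal form, then so does $H$, and $\mu(H)=\mu(H/\xi H)$.
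\end{prop}

\begin{proof}
Write $z\nabla_\xi h=\Phi h$, where $\Phi$ has the parity of $\xi$ and belongs to the ring $\cD_0$ of polynomials in $z\nabla_{s_i},z\nabla_{\theta_i}$ with coefficients in $O[[\xi,z]]$. Every odd element of $\cD_0$ lies in $z^{1/2}\cD$.

Suppose first that $\xi$ is even. Let $\Phi_0(s,\xi,p)$ be obtained from $\Phi$ by replacing $z\nabla_{s_i}$ by $p_i$, and $z,\theta_i,z\nabla_{\theta_i}$ by zero. Extend each $u_j$ to $S[[\xi,w]]$ by solving
$$\partial_\xi u_j=\Phi_0(s,\xi,\partial_su_j)$$
recursively in powers of $\xi$. Initial values which agree, or agree modulo $w$, give solutions which do the same. Thus (\ref{model}) remains flat and the blocks are unchanged. The given normal form extends uniquely to a horizontal map $g\colon H\to O((w))[[\xi]]^r$.

On the target, consider $\Xi=\nabla_\xi-z^{-1}\Phi$. Here $z\nabla_{s_i}=z\partial_{s_i}+\partial_{s_i}u$, and a term of $\Phi$ containing an odd factor contains at least two. By the choice of $u$, it follows that $\Xi=\partial_\xi-A$, where $A$ is a diagonal differential operator in $s,\eta$ with coefficients in $\tilde O[[\xi]]$. Since $\Xi g(h)=0$, the pole of $g(h)$ in $w$ is no worse than at $\xi=0$. As $h$ generates $H$, the map $g$ takes values in $O[[\xi]]((w))^r$, so it is a normal form.

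The operator $\Xi$ preserves $V^c$. The module $M_J$ is generated by the projection of $g(h)$ under $\cD_0$, $w$, the $\eta_i$ and the $\partial_{\eta_i}$. Commutators in $\cD_0$ are divisible by $z$, so $[\Xi,\cD_0]\subset\cD_0$, and $[\Xi,\eta_i]$ and $[\Xi,\partial_{\eta_i}]$ lie in $z^{-1/2}\cD_0^{\mathrm{odd}}\subset\cD$. Hence $\Xi$ preserves $M_J$. For $M_J\subset V^{c_0}$ and $c\ge c_0$, it therefore acts on the finitely generated $S[[\xi]]$-module
$$Q=V^{c_0}/(M_J+V^c),$$
with $[\Xi,\xi]=1$. The $\xi$-power torsion of $Q$ is $\Xi$-stable. If $\xi^k$ kills it, so does $[\Xi,\xi^k]=k\xi^{k-1}$, so it is zero. Thus $\rank_{S[[\xi]]}Q=\rank_SQ/\xi Q$. Since $Q/\xi Q$ is the corresponding module for $H/\xi H$, the exponents agree by (\ref{ranks}).

If $\xi$ is odd, we leave $u$ unchanged and extend the given normal form $g_0$ horizontally to $g$. Then $g(h)=(1+z^{-1}\xi\Phi)g_0(h)$. This operator is a unit of $\cD$, so $g(h)$ and $g_0(h)$ generate the same $\cD$-module, and $L_J$ is unchanged.
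\end{proof}

For a connection over $K$, let $\deg$ denote the real part of the residue of its determinant. This is the sum of all its exponents. Odd variables can lower the exponents, and we need to know that on average they do so only slightly.

\begin{prop}\label{bounds}
Suppose $m=0$, and $H$ has a normal form with a single block, with exponents $c_1,\dots,c_r$.
\begin{enumerate}
\item If $H/\theta H$ has a quotient connection $H'$ of rank $r'>0$, then $\min c_j\le\deg(H')/r'$.
\item $\max c_j\ge\deg(H/\theta H)/r-(1+\log_2r)/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $\cH=H\otimes_{K[[z]]} K[[w]]$ with its image in $L\otimes\C[\eta]$, and let $L^0\subset L$ be the lattice obtained from it by setting $\eta=0$. In (1), $H'\otimes K[[w]]$ has an element of order at most $\deg(H')/r'$. Any lift to $L^0$ satisfies the same bound, which proves (1).

The exponents of $L^0$ add up to $\deg(H/\theta H)$. For (2), it therefore suffices to show that the determinant of $L^0\subset L$ has $z$-adic valuation at most $r\ell/2$, where $\ell=1+\log_2r$. We do this by deforming $L^0$.

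Write $\partial_i=\partial_{\eta_i}$, and note that $z^{1/2}\partial_i$ preserves $\cH$. Introduce even variables $t_{ij}$ for $i<j$, and put
$$\Theta=\exp\Bigl(\sum t_{ij}\partial_i\partial_j\Bigr),\qquad \epsilon\colon\cH[[t]]\to L[[t]],\quad \epsilon(h)=(\Theta h)|_{\eta=0}.$$
Let $h_1,\dots,h_r$ be a basis of $H$. The operator $\Theta^{-1}\theta_i\Theta$ is $\theta_i$ plus a combination of the $z^{1/2}\partial_j$ with coefficients linear in $t$. It preserves $\cH[[t]]$, and $\epsilon$ kills its image. By Nakayama's lemma, the $\epsilon(h_k)$ span the image $L^t$ of $\epsilon$ over $K[[t,w]]$.

As $z\partial_{t_{ij}}\epsilon(h_k)=\epsilon(z\partial_i\partial_jh_k)\in L^t$, the determinant $\delta$ of the $\epsilon(h_k)$ in a basis of $L$ satisfies $z\partial_{t_{ij}}\delta=f_{ij}\delta$ with $f_{ij}\in K[[t,w]]$. Comparing $w$-adic valuations shows that $z$ divides $f_{ij}$. So all $t$-derivatives of $\delta$ are multiples of $\delta$, and $\delta$ is a power of $w$ times a unit. We may therefore compute the required valuation using $L^t$ over $K'[[w]]$, where $K'=\Frac K[[t]]$.

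Consider the $K'$-linear map
$$(L/wL)^*\otimes K'\to K'[\eta]^r,\qquad \varphi\mapsto\bigl(\varphi(\Theta h_k)\bigr)_k.$$
It is injective, since the $\eta$-coefficients of the $h_k$ span $L$. Its image is stable under the operators $\partial_{t_{ij}}-\partial_i\partial_j$. The forms of lowest $\eta$-degree of the elements of the image therefore span an $r$-dimensional space stable under all $\partial_i\partial_j$. If such a form involves $\eta^I$, its derivatives with respect to the even subsets of $I$ are linearly independent. Hence $2^{|I|-1}\le r$, that is, $|I|\le\ell$.

Thus, for every linear form $\varphi$ on $L\otimes K'[[w]]$ which is non-zero modulo $w$, there are $k$ and $I$ with $|I|\le \ell$ such that $\varphi(\epsilon(\partial^Ih_k))$ is a unit. Since $z^{|I|/2}\partial^Ih_k\in\cH$, each of the $r$ elementary divisors of $L^t$ has $z$-adic valuation at most $\ell/2$.
\end{proof}

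\section{A motivic measure}

In this section and the next two, the base field is $\C$, cohomology has complex coefficients, and $X$ is connected, non-singular and projective.

Choose a homogeneous basis $\phi_0=1,\phi_1,\dots$ of $H^*(X)$, with coordinates $\tau_i$. Let $\tau^{(2)}$ denote the component of $\tau=\sum\tau_i\phi_i$ in $H^2$, let $\tau'$ denote the other even coordinates, and let $\theta$ denote the odd ones. The big quantum product $\star$ defines the flat \emph{quantum connection}
$$\nabla_{\tau_i}=\partial_{\tau_i}+z^{-1}\phi_i\star{},\qquad \nabla_z=\partial_z-z^{-2}E\star{}+z^{-1}\gamma,$$
where $E=c_1(X)+\sum(1-\frac12\deg\phi_i)\tau_i\phi_i$ and $\gamma$ acts on $H^j(X)$ by $(j-\dim X)/2$.

For an effective curve class $\beta$ modulo torsion, put $x^\beta=Q^\beta e^{\tau^{(2)}\cdot\beta}$, where $Q^\beta$ is the Novikov monomial. Set $\deg x^\beta=2c_1(X)\cdot\beta$ and $\deg\tau_i=2-\deg\phi_i$. Let $R_X$ be the domain of finite sums of homogeneous series $\sum f_\beta(\tau')x^\beta$ with polynomial coefficients $f_\beta$. By the divisor, unit and dimension axioms, $\phi_i\star$ and $E\star$ have entries in $R_X[\theta]$.

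The even $\partial_i=\partial_{\tau_i}$ act on $R_X$. Comparing leading monomials shows that their field of constants in $\Frac R_X$, and hence in its algebraic closure, is $\C$. A homomorphism $p\colon R_X\to K$ has a Taylor expansion
$$\hat p\colon R_X\to K[[s]],\qquad f\mapsto\sum_Ip(\partial^If)s^I/I!,$$
through which the quantum connection becomes a connection $H_p$ over $K[[s]][\theta]$.

\begin{lem}\label{generic}
Suppose $p$ is injective.
\begin{enumerate}
\item $H_p$ has a normal form.
\item The generalized eigenspaces of $U$ on $H^*(X)\otimes K$ are the local factors of the quantum algebra. The differentials $du_J$ are distinct, and $\partial_0u_J=1$.
\item At $s=\theta=0$, each summand $H_J$ has degree $0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $K$ to be the algebraic closure of $\Frac R_X$. Set $\theta=0$, and choose a basis over $K((w))$ in which $\nabla_z=\partial_z+\partial_z(u/z)+A/z$. Here $u$ is diagonal with entries in $K[w]$ of degree less than $e$, and $A$ is a matrix over $K$ commuting with $u$. We can arrange that no two eigenvalues of $A$ differ by a non-zero element of $\frac1e\Z$. Write $\nabla_{\tau_i}=\partial_i+\partial_iu/z+B_i$. Flatness gives
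$$z\partial_zB_i=\partial_iA+[B_i,\,z\partial_z(u/z)+A].$$
Comparing powers of $w$, we find that $B_i$ commutes with $u$ and is independent of $w$. So $\partial_iA=[A,B_i]$, and the eigenvalues of $A$ lie in $\C$. After Taylor expansion, the flat connection $\partial_i+B_i$ is trivialized by a matrix over $K[[s]]$ commuting with $u$, and in the new basis $A$ is constant. Putting $A$ in Jordan form and extending horizontally in $\theta$ proves (1).

Let $\pi$ be the projection to a local factor, $r$ its dimension, and $\chi$ the corresponding character. Flatness gives $\partial_iU=\phi_i\star{}+[\phi_i\star{},\gamma]$. As $\pi$ commutes with quantum multiplication and $\partial_i\pi$ is off-diagonal,
$$r\,\partial_i\chi(E)=\partial_i\tr(U\pi)=\tr((\partial_iU)\pi)=r\chi(\phi_i).$$
Thus $d\chi(E)$ determines $\chi$, which proves (2). The residue of $\det H_J$ is $\tr(\gamma\pi)$. This vanishes because $\pi$ is self-adjoint and $\gamma$ is skew-adjoint for the Poincar\'e pairing.
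\end{proof}

We put $\mu(X)=\mu(H_p)$ for any injective $p$. By Lemma~\ref{formal}(1), the same formula holds whenever $\hat p$ is injective and $H_p$ has a normal form.

We will use the following test for injectivity. Let $\omega$ be ample and let $A$ be a domain complete for a valuation trivial on $\C$. Consider a substitution $R_X\to A[[s]]$ of the form
\begin{equation}\label{subst}
x^\beta\mapsto c_\beta e^{s^{(2)}\cdot\beta},\qquad\tau'\mapsto\tau'_\circ+s',
\end{equation}
where $c_\beta$ has valuation $\omega\cdot\beta$ and $\tau'_\circ$ has entries in $A$. It is injective, because the part of lowest valuation in the image of a non-zero series is a finite combination of distinct exponentials with non-zero polynomial coefficients.

\begin{thm}[Iritani {\cite[Theorems 1.1 and 5.18]{Ir}}]\label{iritani}
Let $\pi\colon\tilde X\to X$ be the blow-up of a connected non-singular subvariety $\iota\colon Z\to X$ of codimension $r\ge2$, with exceptional divisor $D$. Map the Novikov monomials of $X$, $\tilde X$ and $Z$ to $A=\C((\fq^{-1/(2r-2)}))[[Q]]$ by
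$$Q^\beta,\qquad Q^{\pi_*\beta}\fq^{-D\cdot\beta},\qquad Q^{\iota_*\beta}\fq^{-c_1(N_{Z/X})\cdot\beta/(r-1)}$$
respectively. There is an invertible formal change of (even and odd) variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ from $H^*(\tilde X)$ to $H^*(X)\oplus H^*(Z)^{r-1}$, defined over $A$, under which the quantum connection of $\tilde X$ is isomorphic over $A[[\tilde\tau]][[z]]$ to the direct sum of the pull-backs of those of $X$ and of the $r-1$ copies of $Z$.
\end{thm}

\begin{thm}\label{measure}
The assignment $X\mapsto\mu(X)$ extends to a motivic measure $\mu\colon K_0(\Var_\C)\to\Z[\Gamma]$ with $\mu(\L)=1$.
\end{thm}

\begin{proof}
In the setting of Theorem~\ref{iritani}, let $K$ be an algebraically closed field containing $A[[\tilde\tau^{\mathrm{even}}]]$. The map $R_{\tilde X}\to K$ is injective, since distinct Novikov monomials have distinct images. As the change of variables is invertible, the maps from $R_X$ and $R_Z$ have the form (\ref{subst}), so they too are injective. We take Taylor expansions and apply Lemma~\ref{formal}(2). Blocks from different summands stay distinct, since by Lemma~\ref{generic}(2) each $u_J$ depends on the unit coordinate of its own summand and on no other unit coordinate. Hence
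\begin{equation}\label{blowup}
\mu(\tilde X)=\mu(X)+(r-1)\mu(Z).
\end{equation}

Let $V$ be a vector bundle of rank $r\ge2$ on $Z$. In $X'=\bbP(V\oplus\mathcal O)\times\bbP^2$, consider $Z_1=Z\times\mathrm{pt}\subset Z_2=Z\times\bbP^2$, with $Z$ embedded as the zero section. Blowing up $Z_1$ and then the proper transform of $Z_2$ gives the same variety as blowing up $Z_2$ and then the inverse image of $Z_1$. The latter is $\bbP(V)$, of codimension $3$. By (\ref{blowup}),
$$(r+1)\mu(Z)+(r-1)\bigl(\mu(Z_2)+\mu(Z)\bigr)=(r-1)\mu(Z_2)+2\mu(\bbP(V)),$$
so $\mu(\bbP(V))=r\mu(Z)$. Thus $\mu(\tilde X)-\mu(D)=\mu(X)-\mu(Z)$, and Bittner's presentation \cite{Bi} shows that $\mu$ extends additively to $K_0(\Var_\C)$. We have $\mu(\mathrm{pt})=1$ and $\mu(\bbP^1)=2$, so $\mu(\L)=1$.

It remains to treat a product $X_1\times X_2$. By the quantum K\"unneth formula \cite{Be,Kau}, its quantum product along
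\begin{equation}\label{slice}
H^*(X_1)\otimes1+1\otimes H^*(X_2)
\end{equation}
is the tensor product of those of the factors. Let $p\colon R_{X_1\times X_2}\to K$ be restriction to the even part of (\ref{slice}), where $K$ contains the ring of series in the variables of both factors. Then $\hat p$ has the form (\ref{subst}), so it is injective.

Along (\ref{slice}), $H_p$ is the exterior product of the generic connections of $X_1$ and $X_2$, up to a redundant variable (the difference of the two unit coordinates). By Lemmas \ref{formal} and \ref{generic}, this restriction has a normal form, with invariant $\mu(X_1)\mu(X_2)$. The classes in (\ref{slice}) generate the quantum algebra at $p$. By Nakayama's lemma, Proposition~\ref{unfold} therefore applies with $h=1$ as we adjoin the remaining coordinates one at a time. So $H_p$ has a normal form and $\mu(X_1\times X_2)=\mu(X_1)\mu(X_2)$.
\end{proof}

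\section{Resolutions of symmetric powers}

Assume $d=\dim X\ge2$. Let $\Omega\subset\Sym^nX$ be the locus of $n$ distinct points, which is also the non-singular locus. Let $\cS$ be the subring of $K_0(\Var_\C)/(\L-1)$ generated by all the $[\Sym^mX]$.

\begin{prop}\label{resolution}
There is a projective resolution $Y_n\to\Sym^nX$, which is an isomorphism over $\Omega$, such that $[Y_n]\in\cS$.
\end{prop}

We first compute the classes of some iterated configuration spaces. A \emph{forest} $\ff$ of height $h$ is a sequence of surjections of finite sets $\ff_h\to\dots\to\ff_0$, with a coloring of $\ff_h$. Fix a torus $T$ and characters $\chi_1,\chi_2,\dots$ of $T$. Label $\ff_0$ by distinct points of $X$, and label each $\ff_j$, $j\ge1$, by complex numbers which are distinct on each fiber of $\ff_j\to\ff_{j-1}$. Let $C(\ff)$ be the variety of these labellings modulo automorphisms of $\ff$. We let $T$ scale the labels of $\ff_j$ by $\chi_j$.

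For a $T$-variety $C$ and a closed subgroup $A\subset T$, let $C^A$ be the fixed locus and $C_A$ the locus with stabilizer exactly $A$. By Hilbert's Theorem~90, $C_A$ is piecewise the product of $T/A$ with a variety, whose class we denote by $[C_A/T]$.

\begin{lem}\label{forest}
For all $\ff$ and $A$, the variety $C(\ff)^A$ is empty or irreducible, and $[C(\ff)_A/T]\in\cS$. The first assertion also holds with $\A^d$ in place of $X$.
\end{lem}

\begin{proof}
We use induction on $h$ and then on $|\ff_h|$. Allowing the labels of $\ff_h$ to collide embeds $C(\ff)$ as an open subset of a variety $\bar C$. The complement is stratified by varieties $C(\ff')$ with $|\ff'_h|<|\ff_h|$, a merged vertex being colored by the multiset of its original colors. So it suffices to treat $\bar C$. For $h=0$, it is a product of symmetric powers of $X$ with trivial action.

For $h>0$, remove $\ff_h$ and color each element of $\ff_{h-1}$ by the multiset of colors above it, obtaining a forest $\ff^-$. Elementary symmetric functions make $\bar C$ a $T$-equivariant vector bundle over $C(\ff^-)$. Hence $\bar C^A$ is a vector bundle over $C(\ff^-)^A$, which proves the first assertion. By irreducibility, each subgroup $A'$ acts by a single representation $\rho$ on all fibers over $C(\ff^-)^{A'}$. The part of $\bar C$ over $C(\ff^-)_{A'}$ therefore contributes
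$$[C(\ff^-)_{A'}/T]\,[(T\times^{A'}\rho)_A/T]$$
to $[\bar C_A/T]$. The second factor is a sum of classes of tori, since $\rho$ is diagonalizable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{resolution}]
We use Ulyanov's compactification $X\langle n\rangle$ \cite{Ul}, which he proposed as a step towards resolving $\Sym^nX$. It is the non-singular projective $\Sigma_n$-variety obtained by blowing up all the polydiagonals of $X^n$ in order of increasing dimension. Its strata correspond to chains $\pi_0,\dots,\pi_l$ of successively finer partitions of $\{1,\dots,n\}$, with $\pi_l$ discrete.

A point of such a stratum consists of distinct points of $X$ indexed by $\pi_0$, together with $l$ levels of \emph{screens}. At level $j$, each part of $\pi_{j-1}$ carries a configuration, up to translation, of distinct vectors in the relevant tangent space of $X$, indexed by the parts of $\pi_j$ it contains. The screens of each level are taken up to a common dilation. If we do not divide by dilations, we get a torsor under $T=\G_m^l$ on which $\Sigma_n$ acts freely. Writing $C$ for its quotient by $\Sigma_n$, the corresponding stratum of $[X\langle n\rangle/\Sigma_n]$ is $[C/T]$.

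Stratify $X$ so that its tangent bundle is trivial on each piece. This replaces $C$, piecewise and equivariantly, by the analogous variety with screens in $\C^d$. Group the vectors of each screen by their first coordinate, then by their first two coordinates, and so on. This produces a forest $\ff$ of height $ld$ and divides $C$ into pieces $C_0(\ff)$, where $C_0(\ff)\subset C(\ff)$ is the locus on which every screen has center of mass zero.

The centers of mass make $C(\ff)$ an equivariant vector bundle over $C_0(\ff)$, so $C_0(\ff)^A$ is empty or irreducible. Moreover, $C(\ff)^A/T$ and $C_0(\ff)^A/T$ have the same class modulo $\L-1$, since the quotient of $\A^j$ by a finite diagonal group has class $\L^j$. Lemma~\ref{forest} and M\"obius inversion over the finitely many stabilizers give $[C_0(\ff)_A/T]\in\cS$.

The representation $\rho$ of $A$ on the tangent space of $X\langle n\rangle$ is the same at all points of $C_0(\ff)_A$. For $X=\A^d$ this follows from irreducibility. The general case reduces to this one by choosing local analytic coordinates on $X$ which induce the given bases of the tangent spaces.

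Let $Y_n$ be the resolution of $X\langle n\rangle/\Sigma_n$ given by Temkin \cite{Te}. It is projective, is an isomorphism over the non-singular locus, and is functorial for regular morphisms. The corresponding resolution of $\rho/A$ is torus-equivariant, hence toric. Its fiber $\Phi_\rho$ over the origin is a union of torus orbits, and is unchanged if trivial summands are added to $\rho$.

Let $s$ be any point, closed or not, of the piece $C_0(\ff)_A/T$. The $T$-orbit over $s$ has a $\C(s)$-point by Hilbert's Theorem~90, so the residual gerbe at $s$ is $BA$ over $\C(s)$. By formal linearization, the complete local ring of $X\langle n\rangle/\Sigma_n$ at $s$ is that of $(\rho'/A)_{\C(s)}$ at the origin, where $\rho'$ differs from $\rho$ by trivial summands. By functoriality, the fiber of $Y_n$ over $s$ is $(\Phi_\rho)_{\C(s)}$. Noetherian induction now shows that the inverse image of this piece has class $[C_0(\ff)_A/T]\,[\Phi_\rho]\in\cS$.
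\end{proof}

\section{A block of small rank}

Assume that the MRC quotient of $X$ has dimension $b\ge2$. Fix $n$, and write $Y=Y_n$ and $\cY=[X^n/\Sigma_n]$. Let $h_n$ be the dimension of the cohomology of the inertia stack $I\cY$. A conjugacy class with $m_i$ cycles of length $i$ contributes $H^*(\prod_i\Sym^{m_i}X)$. So $h_n$ is at most the $t^n$ coefficient of $\prod_{i\ge1}(1-t^i)^{-\dim H^*(X)}$. This product converges for $|t|<1$, whence
\begin{equation}\label{growth}
\log h_n=o(n).
\end{equation}

\begin{prop}\label{block}
The generic quantum connection of $Y$ has a block of rank at most $h_n$ with an exponent at most $-nb/2$.
\end{prop}

We begin with the geometry. Represent the MRC fibration by a smooth projective morphism $X^\circ\to B^\circ$ with connected fibers, where $X^\circ$ is open in $X$ and $B^\circ$ is open in a non-singular projective variety $B$. Then $B$ is not uniruled \cite{GHS}, so $K_B$ is pseudo-effective \cite{BDPP}. The map $B^n\to\Sym^nB$ is \'etale in codimension one, and every non-trivial permutation has age at least $b/2\ge1$. By the Reid--Tai criterion, $\Sym^nB$ has canonical singularities. Its resolutions thus have pseudo-effective canonical class, so it is not uniruled.

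The cycles on $X^\circ$ whose $n$ points have distinct images form an open subset of $\Omega$, smooth and projective over an open subset of $\Sym^nB$. Let $i\colon F\hookrightarrow Y$ be a very general fiber; it has codimension $nb$. No rational curve passes through its image in $\Sym^nB$. Hence every genus zero stable map to $Y$ which meets $F$ lands in $F$. It follows that $\ker i^*$ is an ideal for the big quantum product of $Y$. We put $H'=H^*(Y)/\ker i^*$.

Next we join $Y$ to $\cY$ by a birational cobordism in the sense of W\l odarczyk \cite{Wl}. Such cobordisms were applied to Gromov--Witten theory in \cite{HLR,Ir}. Let $T=\G_m$.

\begin{lem}\label{cobordism}
There is a smooth connected proper Deligne--Mumford stack $\cW$ with projective coarse space and a $T$-action, which has invariant open substacks $\cY\times(\bbP^1\setminus0)$ and $\cN$. Here $\cN$ is the total space of a line bundle on $Y$, with the scaling action. The parts of these substacks over $\Omega$ glue to $\Omega\times\bbP^1$.
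\end{lem}

\begin{proof}
As $\Sym^nX$ is $\Q$-factorial, $Y$ is the blow-up of an ideal $I$ whose zero set is the complement of $\Omega$. Let $W_0$ be the blow-up of $\Sym^nX\times\bbP^1$ along $(I,\xi)$, where $\xi$ is the coordinate at $0$. The open set where $\xi\ne\infty$ and $I$ generates the exceptional ideal is a line bundle $\cN$ over $Y$. It meets $\Sym^nX\times(\bbP^1\setminus0)$ in $\Omega\times\G_m$. Gluing $\cN$ to $\cY\times(\bbP^1\setminus0)$ gives a smooth separated stack $\cW^\circ$, whose coarse space $W^\circ$ is open in $W_0$.

We compactify as in \cite{Kr}, keeping track of $T$. The frame bundle $M$ of $\cW^\circ$ is a non-singular variety, affine over $W^\circ$, with commuting actions of $T$ and $G=\GL_{nd+1}$, and $\cW^\circ=[M/G]$. Cover $W^\circ$ by the non-vanishing loci of $T$-eigensections $f_j$ of an ample bundle on $W_0$. A large enough finite-dimensional $G\times T$-stable space of sections on $M$ of a power of this bundle embeds $M$ in projective space, with each $M_{f_j}$ closed in the corresponding affine chart. All points of $M$ are then $G$-stable in the closure $\bar M$.

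Equivariant resolution, followed by Kirwan's blow-ups, makes the semistable locus non-singular and equal to the stable locus. These operations are $T$-equivariant and affect neither $M$ nor its stability \cite{Ki,Re}. We take $\cW=[\bar M^{\mathrm{s}}/G]$.
\end{proof}

Write $H^*_T(\mathrm{pt})=\C[\lambda]$, with $\lambda$ the weight of $\cN$. Let $\omega$ be the equivariant Chern class of an ample bundle on the coarse space, linearized to have weight $0$ on $Y$. If $m>0$ is its degree on the lines $\mathrm{pt}\times\bbP^1$, its weight on $\cY\times\infty$ is $-m\lambda$. No other fixed component has this weight, since $\cY\times\infty$ is the sink of the action.

Let $\cH=H^*_T(I\cW)$, a finite free $\C[\lambda]$-module. We use the small equivariant orbifold quantum product \cite{AGV}, with Novikov monomials $q^{\omega\cdot\beta}$. Let
$$\Pi(y)\in\C[\lambda][[q]][y]$$
be the characteristic polynomial of $\omega\star$. By the localization theorem,
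\begin{equation}\label{mult}
-m\lambda\text{ is a root of $\Pi|_{q=0}$ of multiplicity }h_n.
\end{equation}

Like $F\subset Y$, the subvariety $j\colon F\times\bbP^1\hookrightarrow\cW$ is a very general fiber of a smooth projective morphism from an open substack to an open subset of $\Sym^nB$. Genus zero stable maps meeting it therefore land in it. As virtual classes commute with base change, $j^*$ is a homomorphism of small equivariant quantum rings.

The next lemma uses the localization argument of Givental and Brown \cite{Br}, in the manner of \cite[\S4]{Ir}. Put $\F=\C((\lambda^{-1}))$.

\begin{lem}\label{local}
There are a homomorphism $p\colon R_Y\to\F[[q]]$, an even class $v\in H^*(Y)\otimes\F[[q]]$, and a surjection of $\F[[q]]$-modules
$$\rho_0\colon\cH\otimes_{\C[\lambda]}\F[[q]]\to H^*(Y)\otimes\F[[q]]$$
such that $\rho_0(\omega\star\alpha)=v\star_p\rho_0(\alpha)$ and $\rho_0(\ker j^*)\subset\ker i^*$. The operator $v\star_p$ is nilpotent modulo $q$.
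\end{lem}

\begin{proof}
Push-forwards below are taken against virtual classes of spaces of genus zero stable maps. Let
$$\sM\alpha=\alpha+\sum_{\beta\ne0}q^{\omega\cdot\beta}\,\mathrm{ev}_{1*}\frac{\mathrm{ev}_2^*\alpha}{z-\psi_1}$$
be the fundamental solution for $\cW$. It satisfies
\begin{equation}\label{qde}
(zq\partial_q+\omega)\circ\sM=\sM\circ(zq\partial_q+\omega\star{}).
\end{equation}
Let $\sM_\sigma$ be the analogous solution for the big quantum cohomology of $Y$ at a parameter $\sigma$.

Over a complete local ring, Givental's cone of $Y$ consists of the series
\begin{equation}\label{cone}
z+\mathbf t(z)+\sum_{\beta,k}\frac{Q^\beta}{k!}\,\mathrm{ev}_{1*}\frac{\prod_{l=2}^{k+1}\mathrm{ev}_l^*\mathbf t(-\psi_l)}{z-\psi_1},
\end{equation}
where $\mathbf t$ is topologically nilpotent and has no pole at $z=0$. We use two facts from \cite{CG}; see also \cite[Appendix B]{CCIT}. First, each tangent space of the cone is the image under some $\sM_\sigma$ of the series without pole at $z=0$. Second, suppose the virtual classes are twisted by the inverse equivariant Euler class of the index bundle of $\cN$, and the pairing by that of $\cN$. Then $Q^\beta$ is rescaled by $\lambda^{-c_1(\cN)\cdot\beta}$, and the cone is multiplied by a class
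$$\Delta\in1+\lambda^{-1}H^{\mathrm{even}}(Y)[z^{\pm1}][[\lambda^{-1}]].$$

Let $\varepsilon$ have the parity of $\alpha$, with $\varepsilon^2=0$. The $J$-function of $\cW$ at $\varepsilon\alpha$ is $z\sM1+\varepsilon\sM\alpha$. We compute its restriction to $Y$ by virtual localization \cite{GP,CKL}, and expand the resulting rational functions at $z=0$.

If the first marking lies on a component of the curve not mapping into $Y$, then $\psi_1$ has non-zero weight, and the contribution has no pole at $z=0$. Let $\mathbf t(z)$ be the sum of these contributions and $\varepsilon\alpha|_Y$. Otherwise, cut out the maximal connected subcurve which contains the first marking and maps into $Y$. It contributes a twisted integral on $Y$. Each further marking on it or branch attached to it, with the factor for smoothing the node, contributes a term of $\mathbf t(-\psi_l)$. There is no orbifold structure at these points, because $\cW$ is a variety near $Y$. The restriction is thus the twisted form of (\ref{cone}).

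The pole order at $z=0$ of the $q^k$ coefficient is $O(k)$, by the dimension formula for stable maps to $Y$. By homogeneity, so is its degree in $\lambda$. After substituting $q=\lambda^{-c}q'$ with $c$ large and rescaling $\alpha$, we may therefore apply the two facts over $\C[[\lambda^{-1},q']]$. We obtain
\begin{equation}\label{factor}
(\sM\alpha)|_Y=\Delta\,\sM_\sigma\,\rho(\alpha),
\end{equation}
where $\sigma$ is even and independent of $\alpha$, the Novikov monomials of $Y$ are $q^{\omega\cdot\beta}\lambda^{-c_1(\cN)\cdot\beta}$, and $\rho$ is linear with no pole at $z=0$. These monomials and $\sigma$ define $p$. Put $v=\omega|_Y+q\partial_q\sigma$ and $\rho_0=\rho|_{z=0}$. Modulo $q$, the operator $v\star_p$ is cup product with $\omega|_Y$, so it is nilpotent.

The solution $\sM_\sigma$ satisfies (\ref{qde}) with $v\star_p$ in place of $\omega\star$. Hence (\ref{factor}) gives $\rho(\omega\star\alpha)=(zq\partial_q+v\star_p{})\rho(\alpha)$ for $\alpha\in\cH$, and we set $z=0$. At $q=0$, the map $\rho_0$ is restriction to $Y$ followed by an operator congruent to $1$ modulo $\lambda^{-1}$, so $\rho_0$ is surjective. Finally, stable maps meeting $F\times\bbP^1$ or $F$ stay in them, so $\sM$ preserves $\ker j^*$, while $\sM_\sigma$ and $\Delta$ preserve $\ker i^*$. By (\ref{factor}), $\rho(\ker j^*)\subset\ker i^*$.
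\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
By Lemma~\ref{local}, the characteristic polynomial of $v\star_p$ on $H^*(Y)$ divides $\Pi$. Moreover, every eigenvalue of $v\star_p$ on $H'$ is an eigenvalue of $\omega\star$ on $H^*_T(F\times\bbP^1)$. On $F\times\bbP^1$ we have $\omega=\omega|_F+mx$, where $x$ is the class of $\infty$ and $x\star(x+\lambda)=q^m$. By the K\"unneth formula, the eigenvalues there are
$$y_\pm=f+\frac m2\Bigl(-\lambda\pm\sqrt{\lambda^2+4q^m}\Bigr),$$
where $f$ is an eigenvalue for $F$. Thus $f\in\C[[q^{1/e}]]$ for some $e$, and $f(0)=0$. At $q=0$ we have $y_+=0$ and $y_-=-m\lambda$. By nilpotence, the eigenvalues on $H'$ are of the form $y_+$.

The element $\lambda^2+4q^m$ is not a square in the factorial ring $\C[[\lambda,q^{1/e}]]$. So $y_+$ and $y_-$ are conjugate over $\Frac\C[\lambda][[q^{1/e}]]$, and they have the same multiplicity in $\Pi$. By (\ref{mult}), this multiplicity is at most $h_n$.

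We have shown that every eigenvalue of $v\star_p$ on $H'$ has multiplicity at most $h_n$ on $H^*(Y)$. As characteristic polynomials are monic, this is an open condition on $(p,v)\in\Spec R_Y\times H^{\mathrm{even}}(Y)$. It therefore holds at the generic point. So every local factor of the generic quantum algebra with non-zero image in $H'$ has dimension at most $h_n$. By Lemma~\ref{generic}(2), these factors correspond to blocks.

Since $\ker i^*$ is a graded ideal, $H'$ defines a quotient of the generic connection at $s=\theta=0$, of degree $\tr(\gamma|H')$. By Deligne's theorem \cite[4.1.1]{De}, $H'$ is the monodromy-invariant part of $H^*(F)$. By hard Lefschetz, its grading is symmetric about $\dim F$. The degree is therefore $-\frac{nb}2\dim H'$. Hence some block has a non-zero image in this quotient whose degree divided by its rank is at most $-nb/2$. Proposition~\ref{bounds}(1) completes the proof.
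\end{proof}

\section{The main theorem}

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero, and let $X$ be a geometrically connected non-singular projective $k$-variety such that the MRC quotient of $X_{\bar k}$ has dimension at least $2$. There is a motivic measure $\nu$ on $K_0(\Var_k)$, with values in a field of characteristic zero and with $\nu(\L)=1$, such that infinitely many of the $\nu([\Sym^nX])$ are algebraically independent over $\Q$. For $k=\C$, the measure $\mu\colon K_0(\Var_\C)\to\Frac\Z[\Gamma]$ has this property for all such $X$.

In particular, $\nu(\zeta_X(t))$ is not an algebraic function of $t$, and $\zeta_X(t)$ is not rational over $K_0(\Var_k)[1/\L]$.
\end{thm}

\begin{proof}
First let $k=\C$, and suppose the $\mu([\Sym^nX])$ generate a field of finite transcendence degree. They are then algebraic over $\Q[\Gamma_0]$ for a subgroup $\Gamma_0$ of finite rank, which we may choose with $\Gamma/\Gamma_0$ torsion-free. Ordering $\Gamma/\Gamma_0$ and comparing extreme terms, we see that an element of $\Q[\Gamma]$ algebraic over $\Q[\Gamma_0]$ belongs to $\Q[\Gamma_0]$. By Theorem~\ref{measure} and Proposition~\ref{resolution}, $\mu(Y_n)\in\Q[\Gamma_0]$ for all $n$. There is no cancellation in $\mu(Y_n)=\sum_J[P_J]$, so $\Gamma_0$ contains the sum $P_n$ attached to the block of Proposition~\ref{block}.

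Write the least and greatest exponents of $P_n$ as $m_n-\delta_n$ and $m_n+\delta_n$. We have $P_n(1)\le h_n$ and $m_n-\delta_n\le-nb/2$. By Proposition~\ref{bounds}(2) and Lemma~\ref{generic}(3),
$$m_n+\delta_n\ge-\tfrac12(1+\log_2h_n).$$
By (\ref{growth}), $\delta_n\ge nb/4-o(n)$, and $(\log h_n)/\delta_n\to0$. For large $n$, the functions
$$f_n(x)=\frac{\log P_n(e^x)-m_nx}{\delta_n}\qquad(x\in\R)$$
satisfy $|x|\le f_n(x)\le|x|+(\log h_n)/\delta_n$, so they converge to $|x|$. But they all lie in the real span of $x$ and the functions $\log P(e^x)$ with $P\in\Gamma_0$. This is a finite-dimensional space of real analytic functions. It is closed under pointwise limits and does not contain $|x|$, a contradiction.

For general $k$, choose a model of $X$ over a finitely generated subfield $k_0$, and embed $k_0$ in $\C$. The dimension of the MRC quotient is unchanged. So there is an infinite set of $n$ for which the $\mu([\Sym^nX_\C])$ are algebraically independent. A polynomial relation over $\Z$ among the corresponding classes in $K_0(\Var_k)/(\L-1)$ would hold over a finitely generated extension of $k_0$, and that field embeds in $\C$ over $k_0$. These classes therefore generate a polynomial subring. Inverting its non-zero elements gives a non-zero ring, and any residue field of that ring yields $\nu$.

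Finally, an algebraic power series satisfies an equation over $K_1(t)$ for some finitely generated field $K_1$, and its coefficients are then algebraic over $K_1$. So $\nu(\zeta_X(t))$ is not algebraic. As $\nu$ factors through $K_0(\Var_k)[1/\L]$, the last assertion follows.
\end{proof}

\begin{cor}
Let $X$ be a connected non-singular projective variety of dimension at least $2$ over an algebraically closed field $k$ of characteristic zero. If $\zeta_X(t)$ is rational over $K_0(\Var_k)[1/\L]$, then $X$ is rationally connected or is fibered over a curve with rationally connected general fiber. In particular, $X$ is uniruled and has no non-zero regular $p$-forms for any $p\ge2$. \qed
\end{cor}

The bound $2$ in Theorem~\ref{main} is sharp in every dimension. If $C$ is a curve of positive genus with a rational point, the MRC quotient of $C\times\bbP^{d-1}$ is $C$, and $\zeta_{C\times\bbP^{d-1}}(t)=\prod_{i=0}^{d-1}\zeta_C(\L^it)$ is rational \cite{Ka,LL2}.

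\begin{thebibliography}{CCKKM}

\bibitem[AGV]{AGV} D.~Abramovich, T.~Graber, A.~Vistoli, Gromov--Witten theory of Deligne--Mumford stacks, Amer. J. Math. 130 (2008).

\bibitem[Be]{Be} K.~Behrend, The product formula for Gromov--Witten invariants, J. Algebraic Geom. 8 (1999).

\bibitem[Bi]{Bi} F.~Bittner, The universal Euler characteristic for varieties of characteristic zero, Compos. Math. 140 (2004).

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem[Br]{Br} J.~Brown, Gromov--Witten invariants of toric fibrations, Int. Math. Res. Not. (2014).

\bibitem[CCKKM]{CCKKM} L.~Carazolli, L.~F.~Cavenaghi, L.~Katzarkov, M.~Kontsevich, P.~A.~Muniz Martins, A quantum connection approach to rationality, arXiv:2610.06669.

\bibitem[CKL]{CKL} H.-L.~Chang, Y.-H.~Kiem, J.~Li, Torus localization and wall crossing for cosection localized virtual cycles, Adv. Math. 308 (2017).

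\bibitem[CCIT]{CCIT} T.~Coates, A.~Corti, H.~Iritani, H.-H.~Tseng, Computing genus-zero twisted Gromov--Witten invariants, Duke Math. J. 147 (2009).

\bibitem[CG]{CG} T.~Coates, A.~Givental, Quantum Riemann--Roch, Lefschetz and Serre, Ann. of Math. 165 (2007).

\bibitem[De]{De} P.~Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).

\bibitem[DL]{DL} J.~Denef, F.~Loeser, On some rational generating series occurring in arithmetic geometry, arXiv:math/0212202.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris, J.~Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003).

\bibitem[GP]{GP} T.~Graber, R.~Pandharipande, Localization of virtual classes, Invent. Math. 135 (1999).

\bibitem[Gy]{Gy} \'A.~Gyenge, The quantum D-module of product varieties, arXiv:2509.07407.

\bibitem[HM]{HM} C.~Hertling, Yu.~Manin, Unfoldings of meromorphic connections and a construction of Frobenius manifolds, in \emph{Frobenius manifolds}, Vieweg, 2004.

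\bibitem[HLR]{HLR} J.~Hu, T.-J.~Li, Y.~Ruan, Birational cobordism invariance of uniruled symplectic manifolds, Invent. Math. 172 (2008).

\bibitem[Ir]{Ir} H.~Iritani, Quantum cohomology of blowups, arXiv:2307.13555.

\bibitem[Ka]{Ka} M.~Kapranov, The elliptic curve in the S-duality theory and Eisenstein series for Kac--Moody groups, arXiv:math/0001005.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, Birational invariants from Hodge structures and quantum multiplication, arXiv:2508.05105.

\bibitem[Kau]{Kau} R.~Kaufmann, The tensor product in the theory of Frobenius manifolds, Internat. J. Math. 10 (1999).

\bibitem[Ki]{Ki} F.~Kirwan, Partial desingularisations of quotients of nonsingular varieties and their Betti numbers, Ann. of Math. 122 (1985).

\bibitem[Kr]{Kr} A.~Kresch, On the geometry of Deligne--Mumford stacks, Proc. Sympos. Pure Math. 80 (2009).

\bibitem[LL1]{LL1} M.~Larsen, V.~Lunts, Motivic measures and stable birational geometry, Mosc. Math. J. 3 (2003).

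\bibitem[LL2]{LL2} M.~Larsen, V.~Lunts, Rationality criteria for motivic zeta functions, Compos. Math. 140 (2004).

\bibitem[LL3]{LL3} M.~Larsen, V.~Lunts, Irrationality of motivic zeta functions, Duke Math. J. 169 (2020); arXiv:1802.03661.

\bibitem[vdPS]{vdPS} M.~van der Put, M.~Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Re]{Re} Z.~Reichstein, Stability and equivariant maps, Invent. Math. 96 (1989).

\bibitem[Sh]{Sh} V.~Shein, Singularities of symmetric powers and irrationality of motivic zeta functions, arXiv:2508.15065.

\bibitem[Te]{Te} M.~Temkin, Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case, Duke Math. J. 161 (2012).

\bibitem[Ul]{Ul} A.~Ulyanov, Polydiagonal compactification of configuration spaces, J. Algebraic Geom. 11 (2002).

\bibitem[Wl]{Wl} J.~W\l odarczyk, Birational cobordisms and factorization of birational maps, J. Algebraic Geom. 9 (2000).

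\end{thebibliography}

\end{document}
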